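\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[The binary Goldbach problem for almost every real coefficient]
{The binary Goldbach problem for almost every real coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11P32, 11D75, 11K60}

\begin{abstract}
We prove that, for all $\la>0$ outside a set of Hausdorff dimension at most $79/80$, every large integer has the form $p+\lfloor\la q\rfloor$ with $p,q$ prime, with the expected number of representations. For Lebesgue almost every $\la>0$, the gaps between consecutive values of $p+\la q$ tend to zero at a polynomial rate. The main tool is an inverse theorem: if a product function oscillating at a fixed scale has large integrals along lines in many directions, then many of these lines are nearly concurrent.
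\end{abstract}

\maketitle

\section{Introduction}

In this paper we solve the binary Goldbach problem for the linear form $p+\la q$, for Lebesgue almost every coefficient $\la>0$. The letters $p,q$ always denote primes.

Goldbach's conjecture asserts that every even integer $N\ge4$ equals $p+q$. Its analogue for Diophantine inequalities asserts that, if $\la>0$ is irrational, then the gaps between consecutive elements of
$$\{p+\la q:p,q\text{ prime}\}$$
tend to zero. In particular, every large integer should equal $p+\lfloor\la q\rfloor$. As far as we know, it was open whether these gaps are bounded for even one value of $\la$.

Earlier results are of three kinds. The first kind allows exceptional targets. Br\"udern, Cook and Perelli \cite{BCP} proved that, if $\la$ is an algebraic irrational, then $|p+\la q-\tau|<\tau^{-\delta}$ is solvable for all but $O(X^{2/3+2\delta+\ve})$ of the terms $\tau\le X$ of any well-spaced sequence. See \cite{CH,PW} for later work on this exceptional set.

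The second kind treats all targets but allows growing gaps. Montgomery and Vaughan \cite{MV} showed that the gaps between the values $p+q\le X$ are $O(X^{7/72+\ve})$, an exponent that has since been lowered. The Riemann hypothesis gives $O(\log^2X)$, see \cite{MV,ChH}. (The preprint \cite{Pre} reports that the hypothesis has recently been proved. We do not use it.)

The third kind treats almost every $\la$ but fixes the target. Examples are Harman's theorem on small values of $\la q-p$ \cite{Ha} and the theorem of Li and Pan on primes of the form $\lfloor\la q+\be\rfloor$ \cite{LP}.

Our first result has no exceptional targets.

\begin{theorem}\label{thm integers}
For every $\la>0$ outside a set of Hausdorff dimension at most $\frac{79}{80}$,
$$\#\{(p,q):p+\lfloor\la q\rfloor=N\}=(1+o(1))\frac{N}{\la\log^2N}\quad\text{as }N\to\infty.$$
In particular, for these $\la$ every sufficiently large integer equals $p+\lfloor\la q\rfloor$.
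\end{theorem}

Theorem \ref{thm integers} follows from the case $c=0$ of our main result, which counts values in shrinking windows.

\begin{theorem}\label{thm main}
Let $0\le c<\frac1{260}$. For every $\la>0$ outside a set of Hausdorff dimension at most
$$1-\frac{1-260c}{80+160c}<1,$$
and for every $A>0$, we have
\begin{equation}\label{eq main}
\sum_{\tau\le p+\la q<\tau+h}\log p\,\log q=\frac{h\tau}{\la}\Big(1+O_{\la,c,A}\big((\log\tau)^{-A}\big)\Big),
\end{equation}
uniformly for all real $\tau\ge2$ and $\tau^{-c}\le h\le1$.
\end{theorem}

Thus, for almost every $\la$, the gaps between the values of $p+\la q$ near $\tau$ are $O(\tau^{-c})$ for every $c<\frac1{260}$. If we only ask for a null exceptional set and for windows of length one, then one of the two primes can be replaced by an element of an arbitrary set.

\begin{theorem}\label{thm dense}
Let $B\subset\N$. For Lebesgue almost every $\la>0$ and every $A>0$,
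$$\sum_{\substack{p+\lfloor\la n\rfloor=N\\ n\in B}}\log p=\#\big(B\cap[1,N/\la]\big)+O_{\la,B,A}\big(N(\log N)^{-A}\big).$$
In particular, if $\#(B\cap[1,x])\ge x(\log x)^{-C}$ for some $C$ and all large $x$, then for almost every $\la>0$ every sufficiently large integer equals $p+\lfloor\la n\rfloor$ with $n\in B$.
\end{theorem}

We now describe the difficulty informally. Fix a target $\tau$ of size $X$ and choose $\la$ at random. Up to logarithms, the number of representations of $\tau$ has mean $X$, and its variance is expected to be of the same size. So the second moment method can at best show that $\tau$ is missed with probability about $1/X$. There are $X$ targets, and the union bound gives nothing. The obstruction is a Besicovitch configuration: a family of lines $x+\la y=\tau(\la)$, one in each direction, all of which stay away from the points $(p,q)$.

We exclude such a family by using that the points $(p,q)$ form a Cartesian product. Proposition \ref{prop concurrent} shows that many lines of the family must pass close to one point $(a,b)$. This forces the primes to correlate with both $|x-a|^{it}$ and $|x-b|^{it'}$, for some $t,t'$. Since $a+\la b$ has size $X$, one of $a,b$ is far from the origin. The corresponding function is then far from multiplicative, and Vinogradov's method gives a power saving.

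Proposition \ref{prop concurrent} is an $L^2$ analogue of Elekes's theorem \cite{El} that a large family of rich lines in a grid contains many concurrent or many parallel lines. As in \cite{El} and in its quantitative versions \cite{Mu,PRRW}, we view lines as elements of the affine group. Our use of the Cauchy--Schwarz inequality to extract structure from the unknown function $\tau(\la)$ is similar to that of Gowers \cite{Go}. Averaging over a coefficient by means of the Mellin transform is a standard device, see e.g. \cite{Bo}.

Section \ref{section preliminaries} fixes the notation and states the known estimates that we use. Section \ref{section lines} contains the inverse theorem, and involves no arithmetic. In Section \ref{section primes} we estimate the correlations of the primes with $|x-a|^{it}$. Theorems \ref{thm integers}--\ref{thm dense} are proved in Section \ref{section proofs}, and Section \ref{section remarks} lists what remains open.

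\section{Preliminaries}\label{section preliminaries}

\subsection{General notation}

We write $|E|$ for the Lebesgue measure of $E\subset\R$, $\Lambda$ for the von Mangoldt function, and $e(x)=e^{2\pi ix}$. The relation $f\lesssim g$ means $f=O(g)$, and $f\asymp g$ means $f\lesssim g\lesssim f$.

We fix $L\ge2$ and work with $\la\in[1/L,L]$. The number $X$ is a large power of two, $\LL=\log X$, and
$$S(\al)=\sum_{n\le X}\Lambda(n)e(n\al).$$
The numbers $A>0$ and $\ve>0$ are arbitrary. Implied constants may depend on $L,A,\ve$, on fixed cutoff functions and exponents, and on the constants implied in the hypotheses.

We will use that, if $u$ is $C^1$ on an interval $J$ of length $1$ or $2$, then
\begin{equation}\label{eq sobolev}
\sup_J|u|^2\lesssim\int_J\big(|u|^2+|u'|^2\big).
\end{equation}

\subsection{Known estimates}

The first lemma collects three estimates of van der Corput, see \cite[Chapter 2]{GK} and \cite[Chapter VIII]{St}.

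\begin{lemma}\label{lemma vdc}
Let $f$ be a smooth real function on an interval $J$, with $|f''|\asymp\Delta>0$.
\begin{enumerate}[(a)]
\item If $|J|\le\ell$ and $\ell\ge1$, then $\sum_{n\in J}e(f(n))\lesssim\ell\Delta^{1/2}+\Delta^{-1/2}$.
\item If $\omega$ is a fixed smooth function with compact support in $J$, then $\int\omega\, e(f)\lesssim\Delta^{-1/2}$.
\item If $1\le H\le N$ are integers and $z_n=0$ for $n\notin(N,2N]$, then
$$\Big|\sum_nz_n\Big|^2\le\frac{2N}H\sum_{|k|<H}\Big(1-\frac{|k|}H\Big)\sum_nz_{n+k}\overline{z_n}.$$
\end{enumerate}
\end{lemma}

The next lemma is a standard form of the prime number theorem in almost all short intervals.

\begin{lemma}\label{lemma major}
If $U_0\asymp X^{-1/5}$, then
$$\int_{|\al|\le2U_0}\Big|S(\al)-\sum_{n\le X}e(n\al)\Big|^2d\al\lesssim X\LL^{-A}.$$
\end{lemma}

\begin{proof}
Let $H=1/(4U_0)$. By Gallagher's lemma \cite[Lemma 1]{Ga}, the integral is
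$$\lesssim H^{-2}\int_{-H}^X\Big|\sum_{\substack{x<n\le x+H\\1\le n\le X}}(\Lambda(n)-1)\Big|^2dx.$$
The ranges $x\le X^{1/2}$ and $x\ge X-H$ contribute $O(X^{1/2}\LL^2)$. On the remaining range we apply, for dyadic $Y$, the estimate
$$\int_Y^{2Y}\Big|\sum_{x<n\le x+H}\Lambda(n)-H\Big|^2dx\lesssim H^2Y(\log Y)^{-A},\qquad Y^{1/6+\ve}\le H\le Y,$$
of Saffari and Vaughan \cite[\S6]{SV}.
\end{proof}

The last lemma is a special case of a theorem of Matom\"aki and Shao \cite[Theorem 1.3]{MS}. It is needed only for Theorem \ref{thm dense}.

\begin{lemma}\label{lemma MS}
Let $N$ be a large integer, $H=N^{7/10}$, $A\ge2$, and let $g(n)=\sum_{j=1}^3\al_j(n-N)^j$ be a real cubic polynomial. If
$$\Big|\sum_{N<n\le N+H}\Lambda(n)e(g(n))\Big|\ge H(\log N)^{-A},$$
then there is a positive integer $d\le(\log N)^{O(A)}$ with $\operatorname{dist}(d\al_j,\Z)\le(\log N)^{O(A)}H^{-j}$ for $j=1,2,3$.
\end{lemma}

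\section{Rich lines and pencils}\label{section lines}

\begin{definition}
A function $F\in L^2(0,\infty)$ is {\it admissible} if it vanishes outside $[1/(4L),4L]$ and $\|F\|_2\le1$.
\end{definition}

In this section $F,G$ are admissible, and
\begin{equation}\label{eq R}
R(\la,\tau)=\int_0^\infty F(\al)G(\la\al)e(-\tau\al)\,d\al.
\end{equation}
The function $R$ is continuous, and $|R(\la,\tau)|\le\la^{-1/2}$. If $F(\al)=\int f(x)e(\al x)dx$ and $G(\al)=\int g(y)e(\al y)dy$, then $R(\la,\tau)=\int f(\tau-\la y)g(y)dy$. So $R$ integrates $f(x)g(y)$ along the line $x+\la y=\tau$. This line passes through $(a,b)$ when $\tau=a+\la b$.

\subsection{Many rich lines are concurrent}

\begin{proposition}\label{prop concurrent}
Let $E\subset[1/L,L]$ be a Borel set, $\tau:E\to\R$ a Borel function and $\eta>0$. Assume that $|R(\la,\tau(\la))|\ge\eta$ for all $\la\in E$, and let
$$E(a,b)=\{\la\in E:|\tau(\la)-a-\la b|\le1\}.$$
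Then
$$\sup_{(a,b)\in\R^2}|E(a,b)|\gtrsim\eta^{12}|E|^4.$$
\end{proposition}

\begin{proof}
Let $\sigma$ be the supremum. We may assume that $|E|>0$.\\

\noindent{\bf Step 1.} {\it Passing to pairs of lines.} For $\la\in E$, define a unitary operator $\pi_\la$ on $L^2(0,\infty)$ by
$$(\pi_\la u)(\al)=\la^{1/2}u(\la\al)e(-\tau(\la)\al).$$
Its inverse is $(\pi_\la^{-1}u)(\al)=\la^{-1/2}u(\al/\la)e(\tau(\la)\al/\la)$. Consider the vectors
$$v_\la=\pi_\la G\otimes\pi_\la^{-1}\overline F\in L^2\big((0,\infty)^2\big).$$
They have norm at most one and depend measurably on $\la$. Since $\pi_\la$ is unitary,
$$\langle v_\la,\overline F\otimes G\rangle=\langle\pi_\la G,\overline F\rangle\langle\pi_\la^{-1}\overline F,G\rangle=|\langle\pi_\la G,\overline F\rangle|^2=\la|R(\la,\tau(\la))|^2.$$
Thus $\int_Ev_\la\,d\la/\la$ has norm at least $\eta^2|E|$. Expanding the square of this norm gives
\begin{equation}\label{eq pairs}
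\eta^4|E|^2\le\int_E\int_E|\langle v_\la,v_{\la'}\rangle|\,\frac{d\la}\la\frac{d\la'}{\la'}.
\end{equation}

\noindent{\bf Step 2.} {\it The inner products.} For $u\in\{F,G\}$ and $r>0$, let
$$C^u_r(x)=\int_0^\infty u(\al)\overline{u(r\al)}e(x\al)\,d\al,\qquad\gamma_u(r)=\int_0^\infty|u(\al)|^2|u(r\al)|^2d\al.$$
By Fubini's theorem,
\begin{equation}\label{eq gamma}
\int_0^\infty\gamma_u(r)\,dr=\|u\|_2^2\int_0^\infty|u(\al)|^2\frac{d\al}\al\le4L.
\end{equation}
By \eqref{eq sobolev}, Plancherel's theorem and the condition on the support of $u$,
\begin{equation}\label{eq sampling}
\sum_{j\in\Z}\sup_{[j,j+1]}|C_r^u|^2\lesssim\gamma_u(r).
\end{equation}
Let $E_r=\{\la\in E:r\la\in E\}$, and for $\la\in E_r$ define
$$x_r(\la)=\frac{\tau(r\la)-\tau(\la)}\la,\qquad y_r(\la)=r\tau(\la)-\tau(r\la).$$
A change of variables in each inner product gives
$$\langle\pi_\la G,\pi_{r\la}G\rangle=r^{1/2}C^G_r(x_r(\la)),\qquad
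\langle\pi_\la^{-1}\overline F,\pi_{r\la}^{-1}\overline F\rangle=r^{1/2}C^F_r(y_r(\la)).$$
The reason for using both factors is that $x_r$ and $y_r$ together determine the line:
\begin{equation}\label{eq point}
(r-1)\tau(\la)=y_r(\la)+\la x_r(\la).
\end{equation}

\noindent{\bf Step 3.} {\it Counting.} Let $\delta=\eta^4|E|/(4L^3)$. Since $\eta^2\le L$ and $|E|\le L$, we have $\delta\le\frac14$. Substitute $\la'=r\la$ in \eqref{eq pairs}. The range $|r-1|<\delta$ contributes at most $2L\delta|E|\le\frac12\eta^4|E|^2$. Hence
\begin{equation}\label{eq pairs 2}
\eta^4|E|^2\lesssim\int_{|r-1|\ge\delta}\int_{E_r}|C^G_r(x_r(\la))|\,|C^F_r(y_r(\la))|\,d\la\,dr.
\end{equation}
Fix $r>0$ with $|r-1|\ge\delta$. For $j,k\in\Z$, let $E_{r,j,k}$ be the set of $\la\in E_r$ with $\lfloor x_r(\la)\rfloor=j$ and $\lfloor y_r(\la)\rfloor=k$. By \eqref{eq point}, on this set
$$\Big|\tau(\la)-\frac k{r-1}-\la\frac j{r-1}\Big|\le\frac{1+L}\delta.$$
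So $E_{r,j,k}$ is covered by $O(1/\delta)$ of the sets $E\big(\frac k{r-1}+n,\frac j{r-1}\big)$, $n\in\Z$, and therefore $|E_{r,j,k}|\lesssim\sigma/\delta$. By the Cauchy--Schwarz inequality and \eqref{eq sampling}, the inner integral in \eqref{eq pairs 2} is at most
$$|E|^{1/2}\Big(\sum_{j,k}|E_{r,j,k}|\sup_{[j,j+1]}|C_r^G|^2\sup_{[k,k+1]}|C_r^F|^2\Big)^{1/2}
\lesssim\Big(\frac{|E|\sigma}\delta\,\gamma_G(r)\gamma_F(r)\Big)^{1/2}.$$
We integrate in $r$, using the Cauchy--Schwarz inequality and \eqref{eq gamma}, and obtain $\eta^4|E|^2\lesssim(|E|\sigma/\delta)^{1/2}$. Thus $\sigma\gtrsim\delta\eta^8|E|^3\gtrsim\eta^{12}|E|^4$.
\end{proof}

\subsection{Lines through a point}

For $u\in L^2(0,\infty)$ with compact support in $(0,\infty)$, let $\widetilde u(t)=\int_0^\infty u(\al)\al^{-1/2+it}d\al$. Plancherel's theorem in the variable $\log\al$ gives $\|\widetilde u\|_2^2=2\pi\|u\|_2^2$.

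\begin{definition}
For such $u$ and $a\in\R$, let $u_a(\al)=u(\al)e(-a\al)$ and $u^\sharp(\al)=\al u(\al)$. We define
$$M(u,a)=\sup_{t\in\R}|\widetilde{u_a}(t)|,\qquad M^*(u,a)=\sup_{|y|\le1}\big(M(u,a+y)+M(u^\sharp,a+y)\big).$$
\end{definition}

\begin{lemma}\label{lemma pencil}
For every $(a,b)\in\R^2$,
$$\int_0^\infty\sup_{|y|\le1}|R(\la,a+\la b+y)|^2d\la\lesssim\min\{M^*(F,a),M^*(G,b)\}^2.$$
\end{lemma}

\begin{proof}
Let $u(\la)=R(\la,a+\la b)=\int F_a(\al)G_b(\la\al)d\al$. By Fubini's theorem, $\widetilde u(t)=\widetilde{F_a}(-t)\widetilde{G_b}(t)$. Thus
$$\|u\|_2\le\min\{M(F,a)\|G\|_2,\ \|F\|_2M(G,b)\}.$$
The derivative $\partial_\tau R$ is obtained from $R$ by replacing $F$ with $-2\pi iF^\sharp$, and $\|F^\sharp\|_2\le4L$. Now apply \eqref{eq sobolev} in the variable $y\in[-1,1]$, integrate in $\la$, and use the last display for $F$ and $F^\sharp$ at the points $(a+y,b)$.
\end{proof}

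The two results above combine into a maximal inequality. Its constant does not depend on the length of the interval of targets.

\begin{proposition}\label{prop maximal}
Let $I\subset\R$ be a compact interval and $\rho>0$. Assume that
$$\min\{M^*(F,a),M^*(G,b)\}\le\rho$$
whenever $\operatorname{dist}(a+\la b,I)\le1$ for some $\la\in[1/L,L]$. Then, for every $\eta>0$,
$$\Big|\Big\{\la\in[1/L,L]:\max_{\tau\in I}|R(\la,\tau)|\ge\eta\Big\}\Big|\lesssim\rho^{1/2}\eta^{-7/2}.$$
\end{proposition}

\begin{proof}
Let $E$ be the set on the left, which is compact. For $\la\in E$, let $\tau(\la)$ be the least $\tau\in I$ with $|R(\la,\tau)|\ge\eta$. This function is lower semicontinuous, hence Borel. If $E(a,b)\neq\emptyset$, then the hypothesis applies to $(a,b)$, and Lemma \ref{lemma pencil} gives $\eta^2|E(a,b)|\lesssim\rho^2$. By Proposition \ref{prop concurrent}, $\eta^{14}|E|^4\lesssim\rho^2$.
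\end{proof}

\section{Shifted Mellin transforms of the primes}\label{section primes}

In this section we assume that
\begin{equation}\label{eq U}
X^{-1/5}\le U\le X^{1/100}.
\end{equation}

\subsection{An exponential sum}

Given $a,t\in\R$ and an interval $J\subset[1,X]$ that does not contain $a$, let
$$\phi(x)=\frac t{2\pi}\log|x-a|,\qquad Z(J)=\sum_{n\in J}\Lambda(n)e(\phi(n)).$$

\begin{lemma}\label{lemma sum}
Assume that $X^{19/20}\le D\le X^{21/20}$, that $|t|=UD$, and that $|x-a|\asymp D$ for all $x\in J$.
\begin{enumerate}[(a)]
\item If $|a|\gtrsim X$, then $Z(J)\lesssim X^{19/20+\ve}$.
\item For every $a$, we have $Z(J)\lesssim X\LL^{-A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $J\ne\emptyset$. On $J$ we have $|\phi''|\asymp U/D$, and
\begin{equation}\label{eq U/D}
X^{-1.25}\le U/D\le X^{-0.94}.
\end{equation}

(a) Vaughan's identity \cite[Chapter 24]{Da}, with both parameters equal to $X^{1/8}$, gives $Z(J)\lesssim X^\ve(X^{1/8}+Z_1+Z_2)$. Here
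$$Z_1=\sum_{m\le X^{1/4}}\max_{J'}\Big|\sum_{n:\,mn\in J'}e(\phi(mn))\Big|,$$
where $J'$ runs over the subintervals of $J$, and
$$Z_2=\Big|\sum_{\substack{M<m\le2M,\ N<n\le2N\\ mn\in J}}\xi_m\zeta_ne(\phi(mn))\Big|$$
for some $|\xi_m|,|\zeta_n|\le1$ and some powers of two $M,N\ge\frac12X^{1/8}$ with $MN\le X$. By symmetry we can assume that $N\le M$, so $N\le X^{1/2}$.

The phase in $Z_1$ has second derivative of size $m^2U/D$. By Lemma \ref{lemma vdc}(a) and \eqref{eq U/D},
$$Z_1\lesssim\sum_{m\le X^{1/4}}\Big(X(U/D)^{1/2}+m^{-1}(D/U)^{1/2}\Big)\lesssim X^{0.78}.$$

To estimate $Z_2$, let $\Psi(x)=x^2\phi''(x)$ and $\kappa=U|a|/D^2$. Then
$$\Psi'(x)=\frac{tax}{\pi(x-a)^3},\qquad\text{so}\qquad|\Psi'(x)|\asymp\kappa x\ \text{ on }J.$$
The hypothesis $|a|\gtrsim X$ implies that $|a|\asymp X+D$. Thus
\begin{equation}\label{eq kappa}
X^{-1.25}\lesssim\kappa\lesssim X^{-0.89}.
\end{equation}
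Fix $k\ge1$ and $n$ with $n,n+k\in(N,2N]$. The real numbers $m\in(M,2M]$ with $mn,m(n+k)\in J$ form an interval. On this interval, by the mean value theorem, the function $g(m)=\phi(m(n+k))-\phi(mn)$ satisfies
$$|g''(m)|=m^{-2}\big|\Psi(m(n+k))-\Psi(mn)\big|\asymp kN\kappa.$$
Let $H=\lfloor X^{1/10}\rfloor\le N$. We apply the Cauchy--Schwarz inequality in $m$, then Lemma \ref{lemma vdc}(c) in $n$, and then Lemma \ref{lemma vdc}(a) in $m$. This gives
\begin{align*}
Z_2^2&\lesssim\frac{MN}H\Big(MN+N\sum_{1\le k<H}\big(M(kN\kappa)^{1/2}+(kN\kappa)^{-1/2}\big)\Big)\\
&\lesssim\frac{X^2}H+X^2(HN\kappa)^{1/2}+X\Big(\frac N{H\kappa}\Big)^{1/2}\\
&\lesssim X^{1.9}+X^{1.855}+X^{1.825},
\end{align*}
where the last line uses \eqref{eq kappa} and $N\le X^{1/2}$. This proves (a).

(b) Discard $O(X^{0.99})$ integers of $J$, and split the others into disjoint blocks $(N,N+H]$, where $N\ge X^{0.99}$ is an integer, $H=N^{7/10}$ and $[N,N+H]\subset J$. On each block, $\phi$ differs from its cubic Taylor polynomial at $N$ by
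$$O(|t|H^4/D^4)=O(UH^4/D^3)=O(X^{-0.04}).$$
The quadratic coefficient $\al_2$ of this polynomial has size $U/D$. By \eqref{eq U/D}, every positive integer $d\le\LL^{O(A)}$ satisfies $\operatorname{dist}(d\al_2,\Z)=d|\al_2|\gtrsim X^{-1.25}$. On the other hand, $H^{-2}\le X^{-1.38}$. So the conclusion of Lemma \ref{lemma MS} fails for large $X$, and the block contributes $O(H\LL^{-A})$. Summing over the blocks proves (b).
\end{proof}

\subsection{Localization in frequency}

\begin{proposition}\label{prop mellin}
Let $\omega$ be a fixed smooth function with compact support in $(0,\infty)$, and let $u(\al)=U^{1/2}S(U\al)\omega(\al)$.
\begin{enumerate}[(a)]
\item If $|a|\gtrsim X$, then $M(u,Ua)\lesssim X^{19/40+\ve}$.
\item For every $a\in\R$, we have $M(u,Ua)\lesssim X^{1/2}\LL^{-A}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $t\in\R$. We have to estimate
\begin{equation}\label{eq mellin sum}
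U^{1/2}\sum_{n\le X}\Lambda(n)\Phi(U(n-a)),\qquad\text{where }\ \Phi(y)=\int_0^\infty\omega(\al)\al^{-1/2+it}e(y\al)\,d\al.
\end{equation}
Let $C$ be a large constant depending on $\omega$. Call $y$ {\it resonant} if $|t|\ge1$ and $|t|/C\le|y|\le C|t|$.

If $y$ is not resonant, then two integrations by parts give $\Phi(y)\lesssim(1+|y|)^{-2}$. Indeed, for $|t|<1$ the factor $\al^{it}$ has bounded derivatives. For $|t|\ge1$, the phase $t\log\al+2\pi y\al$ has first derivative of size $|t|+|y|$ and higher derivatives $O(|t|)$. So the non-resonant terms contribute $O(U^{1/2}(1+U^{-1})\LL)=O(X^{1/10}\LL)$ to \eqref{eq mellin sum}.

Now assume that $|t|\ge1$. For $y\ne0$ let $V(y)=|y|^{it}\Phi(y)$. By Lemma \ref{lemma vdc}(b), $V(y)\lesssim|t|^{-1/2}$. With $\omega_0(\al)=\al^{1/2}\omega(\al)$, the substitution $\be=|y|\al$ gives
$$V(y)=\int_0^\infty\omega_0(\be/|y|)\,\be^{it}e(\pm\be)\frac{d\be}\be,$$
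where $\pm$ is the sign of $y$. Hence $yV'(y)$ is given by the same formula with $-\al\omega_0'(\al)$ in place of $\omega_0(\al)$, and so $yV'(y)\lesssim|t|^{-1/2}$ as well.

Let $D=|t|/U$. The $x\in[1,X]$ for which $U(x-a)$ is resonant form at most two intervals, on which $|x-a|\asymp D$. On each of them, $U^{1/2}V(U(x-a))$ has supremum and total variation $O(D^{-1/2})$. Also, $|n-a|^{-it}=\overline{e(\phi(n))}$. By partial summation, the resonant terms contribute
\begin{equation}\label{eq resonant}
\lesssim D^{-1/2}\max_J|Z(J)|,
\end{equation}
where $J$ runs over the subintervals of these intervals.

Let $Q=\max\{D/X,X/D\}$. Since $D\ge1/U$, the trivial bound $Z(J)\lesssim(1+\min\{D,X\})\LL$ shows that \eqref{eq resonant} is
$$\lesssim\big(U^{1/2}+X^{1/2}Q^{-1/2}\big)\LL.$$
This proves (a) when $Q\ge X^{1/20}$, and (b) when $Q\ge\LL^{2A+2}$. In the remaining case of (a), Lemma \ref{lemma sum}(a) bounds \eqref{eq resonant} by $X^{-19/40}X^{19/20+\ve}=X^{19/40+\ve}$. In the remaining case of (b), we apply Lemma \ref{lemma sum}(b) with $2A+1$ in place of $A$.
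\end{proof}

\section{Proofs}\label{section proofs}

Fix a sequence $(u_n)_{n\ge1}$ with $0\le u_n\le1+\log n$, and let
$$T(\al)=\sum_{n\le X}u_ne(n\al),\qquad I_X=\Big[\frac X{9L},\frac X{2L}\Big].$$
By Parseval's identity, for every interval $J$,
\begin{equation}\label{eq parseval}
\int_J\big(|S|^2+|T|^2\big)\lesssim(1+|J|)X\LL^2.
\end{equation}

Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\al>0$ let $\psi(\al)=\chi(\al)-\chi(2\al)$, which is supported in $[\frac12,2]$. Let $U_0$ and $W$ be powers of two with
$$X^{-1/5}\le U_0<2X^{-1/5},\qquad1\le W\le X^{1/100}.$$
The value of $W$ will be chosen later. The letter $U$ runs over the $O(\LL)$ powers of two in $(U_0,W]$, all of which satisfy \eqref{eq U}. Define
$$R_U(\la,y)=\int_0^\infty S(\al)T(\la\al)\psi(\al/U)e(-y\al)\,d\al,\qquad
\Delta_X(\la)=\max_U\max_{y\in I_X}|R_U(\la,y)|.$$
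The first lemma shows that $\Delta_X(\la)$ controls the error for all targets at once.

\begin{lemma}\label{lemma reduction}
Let $\la\in[1/L,L]$, $\frac X{8L}\le\tau\le\frac X{4L}$ and $0<\nu\le h\le1$. For every fixed integer $j\ge1$,
$$\sum_{\tau\le m+\la n<\tau+h}\Lambda(m)u_n-h\sum_{n\le\tau/\la}u_n
\lesssim h\LL\Delta_X(\la)+hX\LL^{-A}+\nu X\LL+\frac{X\LL^2}{(\nu W)^j}.$$
\end{lemma}

\begin{proof}
Choose smooth functions $K^\pm$ supported in $[-1,2]$ such that
$$0\le K^-\le\mathbf 1_{[0,h)}\le K^+,\qquad\int K^\pm=h+O(\nu),\qquad\|(K^\pm)^{(j+1)}\|_1\lesssim\nu^{-j}.$$
It is enough to prove the estimate for the sum weighted by $K(m+\la n-\tau)$, where $K=K^\pm$. Only $m,n\le X$ contribute to this sum. So, with $\widehat K(\al)=\int K(y)e(-\al y)dy$, it equals
$$\int_\R S(\al)T(\la\al)\widehat K(\al)e(-\tau\al)\,d\al.$$
We have $\widehat K(\al)\lesssim\nu^{-j}|\al|^{-j-1}$. By \eqref{eq parseval} on unit intervals, inserting the factor $\chi(\al/W)$ changes the integral by $O((\nu W)^{-j}X\LL^2)$. Since $\chi(\al/W)=\chi(\al/U_0)+\sum_U\psi(|\al|/U)$, the new integral is
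\begin{equation}\label{eq split}
\int K(y-\tau)\Big(P(y)+2\operatorname{Re}\sum_UR_U(\la,y)\Big)dy,
\end{equation}
where
$$P(y)=\int_\R S(\al)T(\la\al)\chi(\al/U_0)e(-y\al)\,d\al.$$
In \eqref{eq split} we have $|y-\tau|\le2$, so $y\in I_X$. Thus the terms $R_U$ contribute $O(h\LL\Delta_X(\la))$.

By Lemma \ref{lemma major}, \eqref{eq parseval} and the Cauchy--Schwarz inequality, we can replace $S(\al)$ by $\sum_{m\le X}e(m\al)$ in $P(y)$, with an error $O(X\LL^{-A})$. Therefore
$$P(y)=\sum_{n\le X}u_n\sum_{m=1}^XU_0\widehat\chi\big(U_0(m-z_n)\big)+O(X\LL^{-A}),\qquad z_n=y-\la n\le\frac X2.$$
Since $2U_0<1$, Poisson summation shows that the inner sum, extended to all $m\in\Z$, equals $1$. By the rapid decay of $\widehat\chi$, the inner sum is then $\mathbf 1_{z_n\ge0}+O((1+U_0|z_n|)^{-2})$. These errors contribute $O(\LL/U_0)$ to $P(y)$. Hence
$$P(y)=\sum_{n\le y/\la}u_n+O(X\LL^{-A})=\sum_{n\le\tau/\la}u_n+O(X\LL^{-A}).$$
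Integrating against $K(y-\tau)$ completes the proof.
\end{proof}

The second lemma shows that $\Delta_X(\la)$ is rarely large.

\begin{lemma}\label{lemma measure}
Let $\theta>0$, and let $E_X(\theta)=\{\la\in[1/L,L]:\Delta_X(\la)\ge\theta X\}$.
\begin{enumerate}[(a)]
\item If $u_n=\Lambda(n)$, then $|E_X(\theta)|\lesssim\theta^{-7/2}W^{13/4}X^{-1/80+\ve}$.
\item For every $(u_n)$ as above, $|E_X(\theta)|\lesssim\theta^{-7/2}W^{13/4}\LL^{-A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\psi_1$ supported in $[1/(4L),4L]$ and equal to $1$ on $[1/(2L),2L]$. Let $\mathcal N=C(WX)^{1/2}\LL$, where $C$ is a large constant. For each $U$, define
$$F(\al)=\mathcal N^{-1}U^{1/2}S(U\al)\psi(\al),\qquad G(\al)=\mathcal N^{-1}U^{1/2}T(U\al)\psi_1(\al).$$
By \eqref{eq parseval}, $F$ and $G$ are admissible. For $\la\in[1/L,L]$, the function \eqref{eq R} satisfies
$$R(\la,Uy)=\mathcal N^{-2}R_U(\la,y).$$
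We claim that Proposition \ref{prop maximal} applies with $I=UI_X$ and $\rho=Y/\mathcal N$, where $Y\lesssim X^{19/40+\ve}$ in case (a) and $Y\lesssim X^{1/2}\LL^{-A}$ in case (b).

In case (b), Proposition \ref{prop mellin}(b), with $\omega=\psi$ and $\omega=\psi^\sharp$, bounds $M^*(F,\cdot)$ everywhere. In case (a), assume that $\operatorname{dist}(Ua+\la Ub,I)\le1$ for some $\la\in[1/L,L]$. Since $1/U\le X^{1/5}$, we have $a+\la b\ge X/(10L)$, and so
$$\max\{|a|,|b|\}\ge\frac X{20L^2}.$$
The larger of $|a|,|b|$ remains $\gtrsim X$ after a shift by at most $1/U$. Since $T=S$, Proposition \ref{prop mellin}(a) bounds $M^*(F,Ua)$ or $M^*(G,Ub)$. This proves the claim.

Now take $\eta=\theta X/\mathcal N^2$ in Proposition \ref{prop maximal} and sum over $U$. We obtain
$$|E_X(\theta)|\lesssim\LL\Big(\frac Y{\mathcal N}\Big)^{1/2}\Big(\frac{\mathcal N^2}{\theta X}\Big)^{7/2}
\lesssim\theta^{-7/2}W^{13/4}\Big(\frac{Y^2}X\Big)^{1/4}\LL^{15/2}.$$
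Since $\ve$ and $A$ are arbitrary, both estimates follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

Let $u_n=\Lambda(n)$. Fix $w$ with $c<w<\frac1{260}$, and fix $\ve>0$ so small that
$$\gamma=\frac1{80}-\frac{13w}4-5\ve>0.$$
For each large power of two $X$, choose $W\asymp X^w$. Let $\mathcal E$ be the set of $\la$ that belong to $E_X(X^{-\ve})$ for infinitely many $X$.\\

\noindent{\bf Part 1.} {\it Formula \eqref{eq main} holds for $\la\in[1/L,L]\setminus\mathcal E$.} It is enough to consider large $\tau$. Choose $X$ with $\frac X{8L}\le\tau\le\frac X{4L}$. Then $\Delta_X(\la)<X^{1-\ve}$ and $h\ge X^{-c}$. Apply Lemma \ref{lemma reduction} with $\nu=X^{-(c+w)/2}$ and a fixed $j\ge2/(w-c)$. All four error terms are $O(hX\LL^{-A})$. By the prime number theorem,
$$\sum_{\tau\le m+\la n<\tau+h}\Lambda(m)\Lambda(n)=\frac{h\tau}\la+O(hX\LL^{-A}).$$
In this sum, each value of one variable allows $O(1)$ values of the other. So the terms in which $m$ or $n$ is not prime contribute $O(X^{1/2}\LL^2)$, and \eqref{eq main} follows.\\

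\noindent{\bf Part 2.} {\it The dimension of $\mathcal E$.} By Parseval's identity, $\int_J|S'|^2\lesssim(1+|J|)X^3\LL^2$ for every interval $J$. Together with \eqref{eq parseval}, this gives
$$|\partial_\la R_U(\la,y)|\lesssim W\int_0^{2W}|S(\al)S'(\la\al)|\,d\al\lesssim W^2X^2\LL^2.$$
Thus $\Delta_X$ is Lipschitz on $[1/L,L]$, with constant $O(X^{2+2w}\LL^2)$. Let $r_X=X^{-1-2w-2\ve}$. For large $X$, every point of $[1/L,L]$ within distance $r_X$ of $E_X(X^{-\ve})$ belongs to $E_X(\frac12X^{-\ve})$. By Lemma \ref{lemma measure}(a), the latter set has measure $O(X^{-\gamma})$. So a maximal $r_X$-separated subset of $E_X(X^{-\ve})$ has $O(X^{-\gamma}/r_X)$ points, and the intervals of radius $r_X$ around these points cover $E_X(X^{-\ve})$.

The series $\sum_XX^{-\gamma}r_X^{s-1}$, taken over the powers of two, converges whenever $s>1-\gamma/(1+2w+2\ve)$. Hence
$$\dim_H\mathcal E\le1-\frac\gamma{1+2w+2\ve}.$$
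By Part 1, the same bound holds for the set of $\la\in[1/L,L]$ at which the conclusion of the theorem fails. This set does not depend on $w$ or $\ve$. Letting $\ve\to0$ and $w\to c$, we see that its dimension is at most $1-\frac{1-260c}{80+160c}$. Taking the union over the integers $L\ge2$ finishes the proof.\qed

\subsection{Proof of Theorem \ref{thm integers}}

The equation $p+\lfloor\la q\rfloor=N$ is equivalent to $N\le p+\la q<N+1$. Apply Theorem \ref{thm main} with $c=0$, $h=1$ and $\tau=N$. Outside a set of $\la$ of dimension at most $\frac{79}{80}$, the solutions have total weight $\sum\log p\log q=(1+o(1))N/\la$. There are $O_\la(N/\log^3N)$ solutions with $\min\{p,q\}\le N/\log^3N$, and their total weight is $o(N)$. Every other solution has weight $(1+o(1))\log^2N$. The theorem follows.\qed

\subsection{Proof of Theorem \ref{thm dense}}

Let $u_n=\mathbf 1_B(n)$, and fix integers $L,A\ge2$. For each large power of two $X$, choose $W\asymp\LL^{2A+3}$ and $\theta=\nu=\LL^{-A-1}$. Lemma \ref{lemma measure}(b), applied with a sufficiently large exponent, gives $|E_X(\theta)|\lesssim\LL^{-2}$. This is summable over the powers of two. By the Borel--Cantelli lemma, almost every $\la\in[1/L,L]$ satisfies $\Delta_X(\la)<X\LL^{-A-1}$ for all large $X$.

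For such $\la$, Lemma \ref{lemma reduction} with $\tau=N$ and $h=j=1$ gives
$$\sum_{\substack{m+\lfloor\la n\rfloor=N\\ n\in B}}\Lambda(m)=\#\big(B\cap[1,N/\la]\big)+O\big(N(\log N)^{-A}\big).$$
The terms in which $m$ is not prime contribute $O(N^{1/2}\log N)$. We conclude by taking the union of the exceptional null sets over $L$ and $A$.\qed

\section{Concluding remarks}\label{section remarks}

The proof does not produce an explicit coefficient $\la$, and it says nothing about Goldbach's conjecture itself. Proposition \ref{prop concurrent} needs bad lines in many directions, while the exceptions for a fixed $\la$ give a family of parallel lines.

We have not optimized the constants $\frac{79}{80}$ and $\frac1{260}$. One expects the gaps between the values of $p+\la q$ to tend to zero for every irrational $\la>0$. An intermediate question is whether the exceptional set in Theorem \ref{thm integers} has Hausdorff dimension zero. For almost every $\la$, a random model suggests that \eqref{eq main} holds for every $c<1$.

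Proposition \ref{prop maximal} makes no reference to primes. It applies to other binary problems with a real coefficient, provided that the saving in the shifted Mellin transforms outweighs the sparseness of the two sequences. It would be interesting to know the best exponents in Proposition \ref{prop concurrent}, since they govern how sparse the sequences can be.

\end{document}
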